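\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}

\newcommand{\dfn}[1]{{\bf #1}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Quantum curves]{Bounded extension from algebraic curves in the bidisk and spectral constants for quantum curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
An algebraic curve in the bidisk has the bounded extension property if each bounded analytic function on it extends to one on the bidisk.
Equivalently, its quantum curve, the class of commuting contractions satisfying the defining equation, has finite spectral constant.
We show that this happens exactly when the horizontal and vertical slices of the curve near the boundary are uniformly separated in the hyperbolic metric.
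No smoothness or transversality is assumed.
More generally, on any algebraic curve, the least norm of an extension of a given function is controlled by its extensions to hyperbolic balls of a fixed radius, with a constant depending only on that radius and the degree.
Such control fails for hypersurfaces in four variables.

The proofs follow hyperbolae as they degenerate to crosses. In two variables we adjoin an arm of each limiting cross to the curve, outside the bidisk, and then estimate a Cauchy integral directly.
\end{abstract}
\maketitle

\section{Introduction}
Let $P\in\C[z_1,z_2]$ be a square free polynomial which vanishes somewhere in $\D^2.$ We call
$V=\{z\in\D^2 \mid P(z)=0\}$
an \dfn{algebraic curve in the bidisk}.
Let $H^\infty(V)$ be the Banach space of bounded functions on $V$ which are locally restrictions of analytic functions, with supremum norm $\|f\|_V.$
We say $V$ has the \dfn{bounded extension property} if $H^\infty(V)=H^\infty(\D^2)|_V.$

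We say $V$ has \dfn{separated slices} if there are $r<1$ and $c>0$ such that
$$\left|\frac{w-w'}{1-\bar{w}w'}\right|\geq c$$
whenever $r<|z|<1,$ $w\neq w',$ and $V$ contains either both of $(z,w),(z,w')$ or both of $(w,z),(w',z).$

The problem of deciding which varieties have the bounded extension property goes back to Rudin \cite{rudin} and Alexander \cite{alexander}; see also \cite[Section 9]{amsurvey}.
Alexander showed that the property can fail, and that it holds for varieties which stay away from the torus and have uniformly separated sheets.
Henkin and Polyakov \cite{hp} obtained it for varieties which cross the boundary transversally (see also \cite{aac}), and Knese \cite{knese} treated distinguished varieties with no singular points on the torus.
Embedded disks and planar domains were studied in \cite{stout, dey}.
Norm preserving extension was characterized by Agler and McCarthy \cite{amnp}. For bounded extension, to our knowledge, no necessary and sufficient geometric condition was available even for distinguished varieties.

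We solve the problem for all algebraic curves in the bidisk (Theorem \ref{criterion}):
\begin{center}
\emph{$V$ has the bounded extension property\\ if and only if $V$ has separated slices.}
\end{center}
In particular, a distinguished variety has the property if and only if no two of its branches are tangent on the torus (Theorem \ref{distinguished}).

The criterion comes from a description of $H^\infty(\D^2)|_V$ which is valid for every curve and allows multiplicities.
Put $\delta(\alpha)=1-|\alpha|.$ For $a\in\D^2$ and $0<\theta\leq 1$ define the \dfn{box}
$$B(a,\theta)=\{z \mid |z_j-a_j|<\theta\delta(a_j) \textrm{ for all } j\}.$$
Given any nonzero polynomial $P,$ a function $\Phi\in\OO(\D^2)$ and an open set $U\subseteq\D^2,$ let
$$\|\Phi\|_{U/P}=\inf_{G\in\OO(U)}\ \sup_U|\Phi-PG|.$$
By Cartan's theorem, each analytic $f$ on $V$ is the restriction of some such $\Phi,$ and for square free $P$ this quantity is the least norm of an extension of $f|_{V\cap U}$ to $U.$
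We prove (Theorem \ref{main}) that
$$\|\Phi\|_{\D^2/P}\leq C(\deg P,\theta)\sup_{a\in\D^2}\|\Phi\|_{B(a,\theta)/P}.$$
Local descriptions of traces in terms of divided differences were given by Vasyunin \cite{vasyunin} in the disk, and related conditions for singular hypersurfaces in strictly convex domains by Alexandre and Mazzilli \cite{alexmaz}.

\subsection{Quantum curves, hyperbolae and the cross}
Define the \dfn{quantum curve} $QV$ to be the class of commuting pairs of Hilbert space contractions $(Z,W)$ with spectra in $\D$ and $P(Z,W)=0.$ Set $f(Z,W)=\Phi(Z,W).$
The \dfn{spectral constant} $K(V)$ is the supremum of $\|f(Z,W)\|$ over $(Z,W)\in QV$ and $\|f\|_V\leq 1.$
Agler's interpolation theorem \cite{ampi} says that the least norm in $H^\infty(\D^2)$ of a function agreeing with $f$ on a finite set is the supremum of $\|f(Z,W)\|$ over jointly diagonalizable pairs of contractive matrices with joint eigenvalues in that set. With And\^o's inequality and Montel's theorem, this gives
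\begin{equation}\label{quantum}
\sup_{(Z,W)\in QV}\|f(Z,W)\|=\|\Phi\|_{\D^2/P}.
\end{equation}

Pascoe \cite{pascoe} studied the quantum annulus by viewing it as the hyperbola $z_1z_2=1/r^2$ and letting it degenerate to the cross $z_1z_2=0.$ There a function splits into two functions of one variable which share a constant term.
We use this splitting in Theorem \ref{four}. The dilation used in \cite{pascoe} is special to hyperbolae, and we work with an integral formula.
The one obstacle to estimating that formula on a general curve is a piece which resembles a nearly degenerate hyperbola. In two variables we can remove the obstacle by adjoining an arm of the limiting cross.
In four variables the constant terms of many hyperbolae can be added up, which gives a counterexample (Theorem \ref{four}).

\section{Adjoining arms of crosses to algebraic curves}\label{secarms}

Until the end of Section \ref{secestimate}, $P$ is any nonzero polynomial of degree at most $n,$ where $n\geq1,$ and the constants in $\lesssim$ and $\asymp$ depend only on $n$ and $\theta.$
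We write $D(\alpha,s)$ for the open disk of center $\alpha$ and radius $s.$

Writing $P(z+h)=\sum c_{jk}h_1^jh_2^k,$ define the \dfn{majorant}
$$M_z(s,t)=\sum|c_{jk}|s^jt^k, \qquad s,t\geq 0.$$
By Cauchy's estimate, it is comparable to the maximum of $|P|$ on the closed polydisk with center $z$ and radii $(s,t).$ Thus
\begin{equation}\label{doubling}
\begin{aligned}
M_z(\lambda s,\mu t)&\leq(\lambda\mu)^nM_z(s,t) &&\textrm{if } \lambda,\mu\geq1,\\
M_\zeta(s,t)&\asymp M_z(s,t) &&\textrm{if } |\zeta_1-z_1|\leq s,\ |\zeta_2-z_2|\leq t.
\end{aligned}
\end{equation}
The same holds for $\partial_sM_z$ and $\partial_tM_z,$ which are the majorants of $\partial_1P$ and $\partial_2P.$
For $a\in\D^2$ put
$$P^\#(a)=M_a,\qquad \eps_1(a)=\frac{s\,\partial_sM_a}{M_a},\qquad \eps_2(a)=\frac{t\,\partial_tM_a}{M_a},$$
all evaluated at $(s,t)=(\delta(a_1),\delta(a_2)).$
So $\eps_j\leq n,$ and $\eps_j(a)$ measures how much $P$ depends on $z_j$ in a box about $a.$
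By \eqref{doubling}, each of the three functions varies by at most a bounded factor on $B(a,1/2).$

We need two standard facts about division, familiar from constant coefficient differential equations; cf.\ \cite[Chapter VII]{hormander}.
First, if $p$ is a polynomial in one variable of degree at most $n,$ then
\begin{equation}\label{circle}
\min_{|\omega|=r}|p(\omega)|\geq(1+16n)^{-n}\max_{|\omega|\leq 2\rho}|p(\omega)|
\end{equation}
for a set of $r\in[\rho,2\rho]$ of measure at least $\rho/2.$ Indeed, take $r$ at distance at least $\rho/(4n)$ from the modulus of each root and compare linear factors.
Second, for $G$ analytic on $B(b,\eta),$
\begin{equation}\label{division}
|G(b)|\,P^\#(b)\leq C(n,\eta)\sup_{B(b,\eta)}|PG|.
\end{equation}
To see this, let $b'$ maximize $|P|$ on the closure of $B(b,\eta/2).$ Apply \eqref{circle} with $\rho=1/2$ to $p(\omega)=P(b+\omega(b'-b)),$ and use the maximum principle for $G$ on the same line.

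We now adjoin vertical lines which miss the bidisk. For the hyperbola $(z_1-1)(z_2-1)=\mu$ the line is $z_1=1,$ an arm of the limiting cross.

\begin{theorem}\label{arms}
There is a polynomial $q$ in one variable, with no zeros in $\D$ and of degree bounded in terms of $n,$ such that $\hat{P}=q(z_1)P$ and its majorant $\hat{M}$ have the following property.
Let $z\in\D^2$ with $P(z)\neq0,$ and let $\sigma$ be the distance from $z_1$ to the zeros of $\hat{P}(\cdot,z_2)$ in $\C.$ Then $\sigma$ is finite, and if $\sigma\geq2\delta(z_1),$ then
$$\hat{M}_z(\sigma,t)\lesssim\hat{M}_z(0,t)\quad\textrm{for all } t\geq0.$$
\end{theorem}
\begin{proof}
Let $p(z_1)$ be the leading coefficient of $P$ as a polynomial in $z_2.$
Let $S$ consist of the zeros of $p$ and of the discriminant in $z_2$ of the square free part of $P.$ The size of $S$ is bounded in terms of $n.$
For $b\in S$ let $b^*$ be a point of $\C\setminus\D$ nearest to $b,$ and take
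$$q(\zeta)=(\zeta-1)\prod_{b\in S}(\zeta-b^*).$$
The first factor makes $\sigma$ finite. For $b\in S$ we have $|b-b^*|\leq|b-z_1|+\delta(z_1),$ so
$$\sigma\leq|z_1-b^*|\leq2|z_1-b|+\delta(z_1).$$
Hence, if $\sigma\geq2\delta(z_1),$ the disk $\Delta=D(z_1,\sigma/4)$ misses $S,$ and
$$\hat{P}(\zeta,\omega)=q(\zeta)p(\zeta)\prod_k(\omega-\phi_k(\zeta)),\qquad\zeta\in\Delta,$$
with each $\phi_k$ analytic on $\Delta.$

Let $g$ be $qp$ or one of the functions $\phi_k-z_2.$ Then $g$ has no zeros in $\Delta,$ by the definition of $\sigma.$
Moreover $g$ takes the value $2g(z_1)$ at no more than $m=\deg\hat{P}$ points. (A nonconstant $\phi_k$ is a root of an irreducible factor of $P$ which vanishes identically on no horizontal line.)
Therefore the branch of $(g/g(z_1))^{1/(m+1)}$ equal to $1$ at $z_1$ omits $0$ and at least one $(m+1)$st root of $2.$
Schottky's theorem gives $|g|\lesssim|g(z_1)|$ on $D(z_1,\sigma/8).$ By \eqref{doubling},
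\begin{align*}
\hat{M}_z(\sigma,t)&\lesssim\hat{M}_z(\sigma/8,t)\\
&\lesssim|q(z_1)p(z_1)|\prod_k\max\big(t,|\phi_k(z_1)-z_2|\big)\leq\hat{M}_z(0,t),
\end{align*}
where the last inequality follows from Jensen's formula.
\end{proof}

\section{Dividing on boxes}

Next we patch local quotients together. They must be chosen so that the result is nearly analytic in $z_j$ wherever $P$ is nearly independent of $z_j.$
We write $\db_j=\partial/\partial\bar{\zeta}_j$ and $\delta_j=\delta(\zeta_j).$

\begin{theorem}\label{patch}
Suppose $\Phi\in\OO(\D^2)$ and $\|\Phi\|_{B(a,\theta)/P}\leq1$ for all $a\in\D^2.$ Then there is a smooth function $v$ such that, at each $\zeta\in\D^2,$
\begin{enumerate}
\item $|\Phi-Pv|\lesssim1,$
\item $|\db_jv|\lesssim\eps_j/(\delta_jP^\#)$ for $j=1,2,$
\item $|\db_1\db_2v|\lesssim\min(\eps_1,\eps_2)/(\delta_1\delta_2P^\#).$
\end{enumerate}
The construction of $v$ is linear in $\Phi,$ and gives $v=G$ when $\Phi=PG.$
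\end{theorem}
\begin{proof}
Let $\eta=\theta/20.$ For $a\in\D^2$ choose $G^0_a\in\OO(B(a,\theta))$ so that $F_a=\Phi-PG_a^0$ has least norm in $L^2(B(a,\theta)).$
The analytic multiples of $P$ form a closed subspace of $L^2$ by \eqref{division}, so $F_a$ exists and is linear in $\Phi.$ The mean value property gives $|F_a|\leq4$ on $B(a,\theta/2).$
Since $P(G_a^0-G_b^0)=F_b-F_a,$ we get from \eqref{division} that
\begin{equation}\label{crude}
|G_a^0-G_b^0|\lesssim1/P^\#\quad\textrm{on } B(a,\eta)\cap B(b,\eta).
\end{equation}

We modify $G_a^0$ when some $\eps_j(a)$ is small.
Put $p_a(\omega)=P(a_1,a_2+\delta(a_2)\omega),$ and let $\|p\|$ denote the sum of the moduli of the coefficients of $p.$
As $M_a(s,t)-M_a(0,t)\leq s\,\partial_sM_a(s,t),$ we have, for $|\zeta_1-a_1|\leq\delta(a_1),$
\begin{equation}\label{slow}
\|p_a\|\geq(1-\eps_1(a))P^\#(a),\qquad \|p_{(\zeta_1,a_2)}-p_a\|\leq\eps_1(a)P^\#(a).
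\end{equation}
By \eqref{circle} there is $c_0=c_0(n,\theta)\in(0,1/2]$ such that, whenever $p_a\neq0,$ the function
$$m_a(r)=\min_{|\omega|=r}|p_a(\omega)|/\|p_a\|$$
is at least $2c_0$ on a subset of $[2\eta,4\eta]$ of measure at least $\eta.$
Say that $a$ has \dfn{type $j$} if $\eps_j(a)\leq c_0/8.$

Suppose $a$ has type $1.$ Let $\lambda_a$ be the probability density on $[2\eta,4\eta]$ proportional to $\max(m_a-c_0,0).$ For $\zeta\in B(a,\eta)$ and $\lambda_a(r)>0$ put
$$C_r\Phi(\zeta)=\frac{1}{2\pi i}\int_{|\omega-a_2|=r\delta(a_2)}\frac{\Phi(\zeta_1,\omega)}{P(\zeta_1,\omega)}\,\frac{d\omega}{\omega-\zeta_2}.$$
By \eqref{slow}, $|P|\geq c_0P^\#(a)/2$ on the contour. Cauchy's formula gives $C_r\Phi=G_a^0+C_rF_a,$ so
\begin{equation}\label{contour}
|C_r\Phi-G_a^0|\lesssim1/P^\#\quad\textrm{on } B(a,\eta).
\end{equation}
Define $G_a=\int\lambda_a(r)\,C_r\Phi\,dr.$
If $a$ has type $2,$ do the same with the variables exchanged. If $a$ has both types, then $P$ has no zeros in $B(a,1)$ and both definitions give $\Phi/P.$
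If $a$ has neither type, let $G_a=G_a^0.$
In every case $G_a$ is analytic on $B(a,\eta)$ and $|G_a-G_a^0|\lesssim1/P^\#$ there. In particular $|\Phi-PG_a|\lesssim1.$

We claim that
\begin{equation}\label{fine}
|G_a-G_b|\lesssim\eps_1/P^\#\quad\textrm{on } B(a,\eta)\cap B(b,\eta),\quad\textrm{if } a_2=b_2.
\end{equation}
If one of $a,b$ is not of type $1,$ then $\eps_1\gtrsim1$ on the intersection, and \eqref{crude} suffices.
If both have type $1,$ they use the same family of contours, so
$$G_a-G_b=\int(\lambda_a(r)-\lambda_b(r))\,(C_r\Phi-G_a^0)\,dr.$$
By \eqref{slow}, $|m_a-m_b|\leq2\|p_a-p_b\|/\|p_a\|\leq4\eps_1(a).$ The normalizing integrals for $\lambda_a$ and $\lambda_b$ are at least $c_0\eta,$ so $|\lambda_a-\lambda_b|\lesssim\eps_1(a).$
Where either density is positive, $|C_r\Phi-G_a^0|\lesssim1/P^\#$ by \eqref{crude} and \eqref{contour}. This proves \eqref{fine}. The same holds with the variables exchanged.

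Take a Whitney partition of unity $(\psi_\alpha)_{\alpha\in\Lambda}$ on $\D,$ with $\psi_\alpha$ compactly supported in $D(\alpha,\eta\delta(\alpha)),$ with bounded overlap, and with $|\nabla\psi_\alpha|\lesssim1/\delta(\alpha).$ Let
$$v(\zeta)=\sum_{a\in\Lambda^2}\psi_{a_1}(\zeta_1)\psi_{a_2}(\zeta_2)G_a(\zeta).$$
The first estimate of the theorem is immediate. Given $\zeta,$ pick $\beta\in\Lambda$ with $\psi_\beta(\zeta_1)\neq0.$ Since $\sum\db\psi_\alpha=0,$ near $\zeta$ we have
$$\db_1v=\sum_a\db\psi_{a_1}(\zeta_1)\,\psi_{a_2}(\zeta_2)\,\big(G_a-G_{(\beta,a_2)}\big),$$
and $\db_1\db_2v$ is the same sum with $\db\psi_{a_2}$ in place of $\psi_{a_2}.$ The other two estimates follow from \eqref{fine} and symmetry.
Finally, the types and the densities do not depend on $\Phi,$ and $\Phi=PG$ gives $G_a=G$ for all $a.$
\end{proof}

\section{The estimate}\label{secestimate}
We can now pass from boxes to the bidisk.

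\begin{theorem}\label{main}
Let $P\neq0$ have degree at most $n$ and let $0<\theta\leq1.$ For every $\Phi\in\OO(\D^2),$
$$\|\Phi\|_{\D^2/P}\leq C(n,\theta)\sup_{a\in\D^2}\|\Phi\|_{B(a,\theta)/P}.$$
When the right side is finite, a function $F\in\Phi+P\OO(\D^2)$ obeying this bound can be chosen to depend linearly on the class of $\Phi$ modulo $P.$
\end{theorem}
\begin{proof}
Replace $P$ by the polynomial $\hat{P}$ of Theorem \ref{arms}, and increase $n$ accordingly. Neither side changes, as $q$ has no zeros in $\D.$
Assume the supremum is at most $1,$ and take $v$ from Theorem \ref{patch}.

We use the weighted Cauchy transform (cf.\ \cite{ba})
$$Th(z)=\frac1\pi\int_\D\left(\frac{1-|\zeta|^2}{1-\bar{\zeta}z}\right)^{2n+1}\frac{h(\zeta)}{z-\zeta}\,dA(\zeta).$$
The weight is analytic in $z$ and equals $1$ at $z=\zeta.$ So if $\delta^{2n+1}h$ is bounded, then $Th$ is continuous on $\D$ and $\db Th=h$ as distributions.
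Let $T_j$ denote $T$ acting in the $j$th variable, and put
$$u=T_1\db_1v+T_2\db_2v-T_1T_2\db_1\db_2v.$$
By \eqref{doubling}, $P^\#$ is at least a positive multiple of $(\delta_1\delta_2)^n,$ so the integrals converge absolutely and locally uniformly. By Fubini's theorem,
$$\db_1u=\db_1v+T_2\db_1\db_2v-T_2\db_1\db_2v=\db_1v,$$
and likewise $\db_2u=\db_2v.$ Thus $v-u$ is analytic. Take
$$F=\Phi-P(v-u).$$
This is linear in $\Phi$ and vanishes when $P$ divides $\Phi.$ As $|\Phi-Pv|\lesssim1,$ it remains to show that $|u(z)|\lesssim1/|P(z)|$ at each $z\in\D^2$ with $P(z)\neq0.$

Fix such a $z.$ Write $M=M_z,$ $e_1=s\,\partial_sM/M$ and $e_2=t\,\partial_tM/M.$
To $\zeta\in\D^2$ associate the scales $s=|1-\bar{\zeta}_1z_1|$ and $t=|1-\bar{\zeta}_2z_2|.$
Note that $s$ dominates each of $\delta_1,$ $\delta(z_1)$ and $|z_1-\zeta_1|,$ and similarly for $t.$ By \eqref{doubling},
$$P^\#(\zeta)\gtrsim\Big(\frac{\delta_1\delta_2}{st}\Big)^nM(s,t),\qquad \eps_j(\zeta)P^\#(\zeta)\lesssim e_j(s,t)M(s,t).$$
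Hence
$$\frac{\eps_j(\zeta)}{P^\#(\zeta)}\lesssim\Big(\frac{st}{\delta_1\delta_2}\Big)^{2n}\,\frac{e_j(s,t)}{M(s,t)}.$$
The kernel of $T_1,$ multiplied by $\delta_1^{-1}(s/\delta_1)^{2n},$ is at most a constant times $1/(s|z_1-\zeta_1|).$ The latter has integral at most $4\pi$ over each dyadic region $\{\zeta_1\mid\rho\leq s<2\rho\}.$ The same is true for $T_2.$
Since $e_j/M$ changes by a bounded factor when $s$ or $t$ changes by a factor of at most $2,$ dyadic sums may be replaced by integrals against $ds/s$ and $dt/t.$

In the first term of $u$ we have $\zeta_2=z_2,$ so $t=1-|z_2|^2\leq2\delta_2,$ and
$$|T_1\db_1v(z)|\lesssim\int_0^\infty\frac{\partial_sM(s,t)}{M(s,t)^2}\,ds\leq\frac{1}{M(0,t)}\leq\frac{1}{|P(z)|}.$$
The second term is handled in the same way. For the third,
\begin{equation}\label{double}
|T_1T_2\db_1\db_2v(z)|\lesssim\int_{\delta(z_1)}^\infty\int_0^\infty\frac{\sqrt{e_1e_2}}{M}\,\frac{dt}{t}\,\frac{ds}{s}.
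\end{equation}
For fixed $s,$ the function $x(t)=M(s,t)/M(s,0)-1$ is a polynomial with nonnegative coefficients and no constant term, so $x\leq tx'\leq nx.$
Either $e_2$ vanishes identically or we may use $x$ as the variable of integration. In both cases,
\begin{equation}\label{inner}
\int_0^\infty\frac{\sqrt{e_2}}{M}\,\frac{dt}{t}\leq\frac{\sqrt{n}}{M(s,0)}\int_0^\infty\frac{dx}{x^{1/2}(1+x)^{3/2}}=\frac{2\sqrt{n}}{M(s,0)}.
\end{equation}

Let $\sigma$ be as in Theorem \ref{arms}. Since $P(\cdot,z_2)$ has a zero at distance $\sigma$ from $z_1,$ we have $|P(z)|\leq\sum_{j\geq1}|c_{j0}|\sigma^j.$ Therefore
$$M(s,0)\geq\max(1,s/\sigma)\,|P(z)|.$$
If $\delta(z_1)\leq s\leq\sigma/2,$ then Theorem \ref{arms} applies and gives
$$s\,\partial_sM(s,t)\leq\frac{ns}{\sigma}M(\sigma,t)\lesssim\frac{s}{\sigma}M(0,t)\leq\frac{s}{\sigma}M(s,t).$$
As $e_1\leq n$ always, we conclude that $e_1\lesssim\min(1,s/\sigma)$ for all $s\geq\delta(z_1)$ and all $t.$
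By \eqref{inner}, the right side of \eqref{double} is at most a constant times
$$\frac{1}{|P(z)|}\int_0^\infty\frac{\min(1,s/\sigma)^{1/2}}{\max(1,s/\sigma)}\,\frac{ds}{s}=\frac{3}{|P(z)|},$$
as required.
\end{proof}

\section{The criterion}
We return to a square free $P$ and its curve $V,$ and constants may now depend on $V.$
Recall that an analytic function which vanishes on $V$ in an open set is divisible by $P$ there.
For $a\in V$ put
$$\tau(a)=\frac{\delta(a_1)|\partial_1P(a)|+\delta(a_2)|\partial_2P(a)|}{P^\#(a)}.$$

\begin{theorem}\label{criterion}
For an algebraic curve $V$ in the bidisk, the following are equivalent.
\begin{enumerate}
\item[(a)] $V$ has the bounded extension property.
\item[(b)] There is a bounded linear extension operator from $H^\infty(V)$ to $H^\infty(\D^2).$
\item[(c)] $K(V)<\infty.$
\item[(d)] There are $\eta>0$ and a compact set $L\subseteq V$ such that, for each $a\in V\setminus L,$ some analytic map $\Pi:B(a,\eta)\rightarrow V$ fixes every point of $V\cap B(a,\eta).$
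\item[(e)] $\tau$ is bounded away from zero off a compact subset of $V.$
\item[(f)] $V$ has separated slices.
\end{enumerate}
\end{theorem}
\begin{proof}
The implications (b)$\Rightarrow$(c)$\Rightarrow$(a) follow from \eqref{quantum}.

(a)$\Rightarrow$(d). Let $\nu:R\rightarrow V$ be the normalization, which is a proper map into $\D^2.$
Since $V$ is semialgebraic, $R$ has finitely many components, each noncompact and of finite topological type.
No end of $R$ is a puncture: otherwise $\nu$ would extend across it, with value in $\D^2$ by the maximum principle, contradicting properness.
So $R$ is the interior of a compact bordered Riemann surface, possibly disconnected.

There is $c>0$ such that each $x\in R$ is the only zero, and a simple one, of a function $g_x$ analytic on $\overline{R}$ with $c\leq|g_x|\leq1$ on $\partial R.$
Indeed, on the component of $x,$ take $\log|g_x|$ to be minus the Green function with pole $x,$ plus a harmonic function chosen to make the conjugate periods multiples of $2\pi.$ Every period vector is attained by a function harmonic on $\overline{R},$ so this correction can be taken from a fixed bounded set. Then normalize, and set $g_x=1$ on the other components.
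By Rouch\'e's theorem, $g_x$ takes each value in $D(0,c)$ exactly once. Let $\gamma_x:D(0,c)\rightarrow R$ be the inverse.

Let $\kappa$ be a power of the product of the $g_y$ over the finitely many $y$ lying above singular points of $V.$ If the power is high enough, then $\kappa g$ descends to an analytic function on $V$ for every $g\in\OO(R).$ Also $|\kappa|\gtrsim1$ off a compact set $L\subseteq V.$
By (a) and the open mapping theorem, $\kappa$ and $\kappa g_x$ have extensions $A$ and $A_x$ to $\D^2$ with norms bounded independently of $x.$
Let $a=\nu(x)\notin L.$ Then $A_x(a)=0$ and $|A(a)|\gtrsim1.$ By Cauchy's estimate there is $\eta>0,$ independent of $a,$ such that $A\neq0$ and $|A_x/A|<c$ on $B(a,\eta).$
Since $(A_x/A)\circ\nu=g_x$ over this box, $\Pi=\nu\circ\gamma_x\circ(A_x/A)$ is the required map.

(d)$\Rightarrow$(b). Let $f\in H^\infty(V)$ and $\theta=\eta/10.$
On a box $B(b,\theta)$ which misses $V,$ the zero function is an extension.
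A box $B(b,\theta)$ which contains some $a\in V\setminus L$ lies in $B(a,\eta),$ where $f\circ\Pi$ is an extension bounded by $\|f\|_V.$
The remaining boxes lie in a fixed compact subset of $\D^2.$ On that set $f$ has an extension bounded by $C\|f\|_V,$ by the open mapping theorem for the surjection of Fr\'echet spaces $\OO(\D^2)\rightarrow\OO(V).$
Now apply Theorem \ref{main}.

(d)$\Leftrightarrow$(e). Fix $a\in V,$ use the coordinates $h_j=(z_j-a_j)/\delta(a_j),$ and write $P_a(h)=P(z)/P^\#(a).$
The moduli of the coefficients of $P_a$ sum to $1,$ we have $P_a(0)=0,$ and $\tau(a)$ is the $\ell^1$ norm of $dP_a(0).$

If $\tau(a)\gtrsim1,$ the implicit function theorem shows that $V$ is a graph over $h_1$ or over $h_2$ in a neighborhood of $0$ of uniform size. Projection onto that graph gives $\Pi.$

Conversely, let $\Pi$ be given. By the Schwarz--Pick lemma its components, in the coordinates $h,$ are bounded by $2$ on $B(a,\eta/2).$ So $h-\Pi(h)=P_a(h)Q(h),$ where $|Q(0)|\lesssim1$ by \eqref{division}. Differentiating,
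$$I-\Pi'(0)=Q(0)\,dP_a(0).$$
As $\Pi$ maps into a curve, $\Pi'(0)$ has a nonzero kernel, so the left side has norm at least $1.$ Thus $\tau(a)\gtrsim1.$

(e)$\Leftrightarrow$(f). Let $p\in\overline{V}\setminus V;$ by symmetry assume $|p_1|=1.$
Choose M\"obius coordinates $x,y$ in the upper half plane $\HH$ so that $p=(0,y_0),$ with $y_0=0$ or $y_0=i.$ Near $p,$ for $\im x\geq0,$ we can write
$$P=U(x,y)\,x^m\prod_l(y-\phi_l(x)),$$
where $U$ is analytic, $U(p)\neq0,$ and the $\phi_l$ are distinct convergent Puiseux series with $\phi_l(0)=y_0.$

Let $a=(x,y)\in V$ be near $p,$ with $y=\phi_k(x).$ Put
$$N_l=|y-\phi_l(x)|+\im y+|\phi_l'(x)|\im x.$$
For a small fixed $\eta,$ the supremum of $|P|$ on $D(x,\eta\im x)\times D(y,\eta\im y)$ is comparable to $P^\#(a)$ by \eqref{doubling}.
Each $|\phi_l'|$ is zero or comparable to a power of $|x|.$ So, after this polydisk is rescaled to unit size, the $l$th factor of the product divided by $N_l$ is uniformly bounded on the doubled polydisk, and its $1$-jet at the center has size comparable to $1.$
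No locally uniform limit of such functions vanishes identically, so the supremum of their product is comparable to $1.$ Therefore $P^\#(a)\asymp|x|^m\prod_lN_l,$ and
$$\tau(a)\asymp\prod_{l\neq k}\frac{|\phi_k(x)-\phi_l(x)|}{N_l}.$$
Each factor is at most $1.$ By compactness, (e) holds if and only if, at every $p,$
\begin{equation}\label{sheets}
|\phi_k(x)-\phi_l(x)|\gtrsim\im\phi_k(x)+|\phi_l'(x)|\im x
\end{equation}
for all $k\neq l$ and all small $x\in\HH$ with $\im\phi_k(x)>0.$

If (f) fails, then a sequence of offending pairs converges to some $p.$ Along a subsequence, $|\phi_k-\phi_l|=o(\im\phi_k)$ for some $k\neq l,$ so \eqref{sheets} fails.

Now assume (f). Then for $k\neq l,$
\begin{equation}\label{weak}
|\phi_k(x)-\phi_l(x)|\gtrsim\im\phi_k(x)
\end{equation}
for small $x\in\HH;$ this is trivial when either value lies outside $\HH.$ By continuity, \eqref{weak} also holds for small real $x.$
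If $y_0=i,$ then \eqref{weak} allows only one series, and \eqref{sheets} is vacuous. So let $y_0=0.$
If $\phi_k$ and $\phi_l$ have different leading terms, or one of them is zero, then $|\phi_k-\phi_l|\gtrsim|\phi_k|+|\phi_l|.$ This gives \eqref{sheets}, since $|x\phi_l'|\lesssim|\phi_l|.$

Suppose finally that they have the same leading term $bx^\beta.$ By \eqref{weak}, $\im(bx^\beta)\leq0$ on $\HH,$ and the inequality is strict because $bx^\beta$ is an open map.
So points $x\in\HH$ with $\im\phi_k(x)>0$ can approach $0$ only tangentially, along a real half axis on which $bx^\beta$ is real. The derivative of $bx^\beta$ on that half axis must be negative.
Hence $-\re\phi_k'\asymp|x|^{\beta-1}\asymp|\phi_l'(x)|$ on the vertical segment from $\xi=\re x$ to $x.$ Integrating along this segment and using \eqref{weak} at $\xi,$ we get
$$\im\phi_k(x)+|\phi_l'(x)|\im x\asymp\im\phi_k(\xi)\lesssim|\phi_k(\xi)-\phi_l(\xi)|.$$
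Since $|\phi_k-\phi_l|$ is comparable to a power of $|x|,$ and $|\xi|\asymp|x|,$ this is \eqref{sheets}.
\end{proof}

Recall that $V$ is a \dfn{distinguished variety} if $\overline{V}\setminus V\subseteq\T^2.$ In the next statement we discard the irreducible factors of $P$ with no zeros in $\D^2.$

\begin{theorem}\label{distinguished}
A distinguished variety has the bounded extension property if and only if no two branches of $\{P=0\}$ are tangent at a point of $\T^2.$
\end{theorem}
\begin{proof}
The zero set of $P$ lies in $\D^2\cup\T^2\cup(\C\setminus\overline{\D})^2$ by \cite{amdv, knese}.
So, near $0,$ each $\phi_k$ above maps $\HH$ into $\HH$ and real points to real points. By reflection it is analytic at $0,$ and $\phi_k'(0)>0.$
If two slopes differ, then \eqref{sheets} holds for that pair. If they agree, it fails on the imaginary axis.
\end{proof}

\section{Hyperbolae in four variables}
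The following example shows that Theorem \ref{main} does not extend to $\D^4.$ We work in $\HH^4,$ with boxes $\prod_jD(a_j,\theta\im a_j).$ The Cayley transform changes small boxes only by a bounded factor in $\theta,$ and preserves algebraicity.

\begin{theorem}\label{four}
Let $V=\{x\in\HH^4\mid(x_1-x_2)(x_3-x_4)=1\}.$
\begin{enumerate}
\item There is $\theta>0$ such that every $f\in H^\infty(V)$ has, on every box of size $\theta,$ an extension bounded by $4\|f\|_V.$
\item Some $f\in H^\infty(V)$ has no bounded extension to $\HH^4.$
\end{enumerate}
\end{theorem}
\begin{proof}
For the first part it suffices to consider boxes centered at $a\in V.$ Let $y_j=\im a_j,$ and suppose $y_1\geq y_2$ and $y_3\geq y_4;$ the other cases differ only by signs. Use the coordinates
$$X=\frac{x_1-x_2}{y_1},\quad Y=\frac{x_3-x_4}{y_3},\quad h_2=\frac{x_2-a_2}{y_2},\quad h_4=\frac{x_4-a_4}{y_4},$$
in which $a=(X_0,Y_0,0,0).$ The polydisk of radius $1/2$ about $a$ lies in $\HH^4,$ and there $V$ is given by $XY=\mu,$ where $\mu=X_0Y_0.$

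If $|X_0|,|Y_0|\leq1/20,$ restrict to $|X|,|Y|<1/4.$ In the variables $4X,4Y$ this is the hyperbola of \cite{pascoe} with $r\geq5.$ As in that paper, split the Laurent series of $f$ into a power series in $X$ and a power series in $Y$ without constant term.
By Cauchy's estimate their norms are at most $\frac{r^2}{r^2-1}\|f\|_V$ and $\frac{2r^2-1}{r^2-1}\|f\|_V.$ Both are analytic in $h_2,h_4,$ and their sum is the extension.

Otherwise, say $|X_0|>1/20$ and $|X_0|\geq|Y_0|.$ For $|X-X_0|<1/40$ we have $|\mu/X-Y_0|<1/20,$ so $f(X,\mu/X,h_2,h_4)$ is an extension.
In both cases the extension is defined on the box of size $1/80$ about $a.$

For the second part, let
$$E(x_1,x_2)=\int_0^1e^{i(tx_1+(1-t)x_2)}\,dt=\frac{e^{ix_1}-e^{ix_2}}{i(x_1-x_2)},$$
so that $|E|\leq\min(1,2/|x_1-x_2|)$ on $\HH^2.$ Given $0<\epsilon<1/2,$ take an integer $m\geq\epsilon^{-2},$ put $\alpha_k=2^k\epsilon$ and $\beta_k=2^{-k}\epsilon,$ and define
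$$f(x)=\sum_{k=1}^mE(\alpha_kx_1,\alpha_kx_2)\,E(\beta_kx_3,\beta_kx_4).$$
On $V,$ writing $\rho_k=2^k|x_1-x_2|,$ we have
$$|f|\leq\sum_k\min\Big(1,\frac{2}{\epsilon\rho_k}\Big)\min\Big(1,\frac{2\rho_k}{\epsilon}\Big)\leq C\log\frac1\epsilon.$$

Let $F\in H^\infty(\HH^4)$ agree with $f$ on $V$ and have norm $A.$ Let $g(u,v)=F(u,u,v,v),$ the restriction of $F$ to the centers of the crosses, and let $\chi_k=e^{i(\alpha_ku+\beta_kv)}.$
Average $g/\chi_k$ over real translations by $[0,S]^2.$ Along some sequence $S\rightarrow\infty,$ these averages converge for every $k$ to analytic functions invariant under real translations, that is, to constants $\gamma_k.$
Bessel's inequality at heights tending to $0$ gives
$$\sum_k|\gamma_k|^2\leq A^2.$$

Now let $\im u=1/\alpha_k$ and $\im v=1/\beta_k,$ so that $|\chi_k|=e^{-2}.$ The point $(u+2^{-k},u,v+2^k,v)$ lies on $V.$ Since $|\partial_jF|\leq A/\im x_j,$
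$$\Big|g(u,v)-\sum_{j=1}^mE(2^{-k}\alpha_j,0)\,E(2^k\beta_j,0)\,\chi_j(u,v)\Big|\leq2A\epsilon.$$
Dividing by $\chi_k$ and averaging gives $|\gamma_k-E(\epsilon,0)^2|\leq2e^2A\epsilon,$ while $|E(\epsilon,0)|^2\geq3/4.$
If $A\leq1/(60\epsilon),$ then every $|\gamma_k|\geq1/2,$ so $A\geq\sqrt{m}/2\geq1/(2\epsilon),$ which is absurd.
Thus $A>1/(60\epsilon),$ although $\|f\|_V\leq C\log(1/\epsilon).$ By the open mapping theorem, restriction from $H^\infty(\HH^4)$ to $H^\infty(V)$ is not onto.
\end{proof}

\subsection{Some remarks}
Applying a linear extension operator to the functions $\langle f(\cdot)x,y\rangle$ extends matrix valued $f$ with the same bound. So, by Theorem \ref{criterion} and And\^o's theorem, a quantum curve with finite spectral constant also has finite complete spectral constant.

If $\tau\geq c$ on all of $V,$ then the proof bounds $K(V)$ in terms of $c$ and $\deg P$ alone. For the hyperbolae $z_1z_2=\mu$ with $1/2\leq\mu<1$ we have $\tau\geq2/3,$ which recovers the uniform boundedness for thin annuli proved by Badea, Beckermann and Crouzeix \cite{bbc}.
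Our constants are far from sharp; see \cite{pascoe, ls} for sharp constants in particular settings.

We have not treated curves which are not algebraic, and we do not know whether Theorem \ref{main} holds for algebraic surfaces in the tridisk.

\end{document}
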